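\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{xcolor}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Wp}{\mathcal W_p}
\newcommand{\dwp}{d_{\mathcal W_p}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\hR}{\widehat R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Snowflakes in $\Wp(\R^2)$]{Snowflakes in Wasserstein spaces\\ -- the plane}
\author{Claude}
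\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{Primary: 30L05; 46B85. Secondary: 49Q22; 46E35}
\keywords{Wasserstein space, snowflake universality, H\"older map, weighted Sobolev space, expander}

\begin{abstract}
Andoni, Naor and Neiman proved that for $p>1$ the $1/p$-snowflake of every finite metric space embeds almost isometrically into the Wasserstein space $\Wp(\R^3)$. They asked whether the quadratic Wasserstein space over the plane is snowflake universal too. We show that it is not. In fact, $\Wp(\R^2)$ is not $\theta$-snowflake universal for any $p\in[1,\infty)$ and any $\theta\in(0,1]$: every H\"older map from a sufficiently large $\ell_\infty$-grid into $\Wp(\R^2)$ almost identifies two points at maximal distance. Thus, for $p>1$, the space $\Wp(\R^d)$ is snowflake universal if and only if $d\ge3$. It also follows that $c_0$ embeds into $\Wp(\R^2)$ neither quasisymmetrically, nor coarsely with a positive compression exponent.
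\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and state of the art}
Over the real line, the Wasserstein distance is the $L^p$-distance of quantile functions, so $\Wp(\R)$ is a convex subset of $L^p$. This description underlies Kloeckner's work on $\mathcal W_2(\R)$ \cite{Kl}, and the study of isometries and isometric embeddings of $\Wp(\R)$ by Geh\'er, Titkos and Virosztek \cite{GTV}. Isometry groups are by now known far beyond the line; for $p=2$, Lenze \cite{Le} treats all Riemannian manifolds. Much less is known about embeddings. The basic question is this: \emph{which metric spaces can be found inside a Wasserstein space?}

For the line the inclusion in $L^p$ imposes strong restrictions. In dimension three hardly any restriction is left. Andoni, Naor and Neiman \cite{ANN} proved that for $p>1$ and every finite metric space $(X,d)$, the snowflake $(X,d^{1/p})$ embeds into $\Wp(\R^3)$ with distortion arbitrarily close to $1$. Their construction draws a graph in $\R^3$ without crossings, and they left the plane open. Specifically, they asked whether the $1/2$-snowflakes of all finite metric spaces embed with bounded distortion into $\mathcal W_2(\R^2)$, and they asked the same about $\mathcal W_1(\R^2)$. These questions go back to Bourgain's problem \cite{Bo} whether $\mathcal W_1(\R^2)$ contains all finite metric spaces with bounded distortion. That problem amounts to deciding whether the Lipschitz-free space of the plane has finite cotype.

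The earlier results on the plane show that it is richer than the line. Naor and Schechtman \cite{NS} proved that $\mathcal W_1(\R^2)$ does not embed into $L^1$; see \cite{GO} for sharper bounds. Austin and Naor, as reported in \cite{ANN}, found the $1/2$-snowflakes of all finite subsets of $\mathcal W_1(\R^2)$ inside $\mathcal W_2(\R^2)$. In the opposite direction, \cite{ANN} contains obstructions to embedding snowflakes with large exponents. These hold in $\R^3$ as well, so they cannot reach the exponent $1/p$. We also point out that finite cotype by itself does not exclude snowflakes, since the Lipschitz-free space over any snowflaked metric space has finite cotype \cite{CU}.

\subsection{Main results, content of the paper}
We answer both questions of Andoni, Naor and Neiman in the negative, for all parameters at once. The table lists the exponents $\theta$ for which the given space is $\theta$-snowflake universal. Grey entries were known.
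$$
\begin{array}{|c|c|c|c|}
\hline
 & \Wp(\R) & \Wp(\R^2) & \Wp(\R^d),\ d\ge3\\
\hline
p=1 & \textcolor{gray}{\text{none}} & \text{none} & \text{(not treated here)}\\
\hline
1<p<\infty & \textcolor{gray}{\text{none}} & \text{none} & \textcolor{gray}{\text{at least all }\theta\le 1/p}\\
\hline
\end{array}
$$
The middle column comes from a stronger statement, which needs only an upper bound on the map. Let $G_m^N=\{-1,-1+\frac1m,\dots,1\}^N$ be the grid with the metric $\|x-y\|_\infty$. Its diameter is $2$.

\begin{theorem}\label{thm:main}
Let $1\le p<\infty$, $0<\theta\le1$ and $\varepsilon>0$. There are $m,N\in\mathbb N$ with the following property. If $f\colon G_m^N\to\Wp(\R^2)$ satisfies
$$
\dwp(f(x),f(y))\le\|x-y\|_\infty^\theta\qquad(x,y\in G_m^N),
$$
then $\dwp(f(x),f(y))<\varepsilon$ for some $x,y$ with $\|x-y\|_\infty=2$.
\end{theorem}

\begin{theorem}\label{thm:cons}
Let $1\le p<\infty$.
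\begin{itemize}
\item[(i)] $\Wp(\R^2)$ is not $\theta$-snowflake universal for any $\theta\in(0,1]$.
\item[(ii)] The unit ball of $c_0$ has no quasisymmetric embedding into $\Wp(\R^2)$.
\item[(iii)] For all $0<\alpha\le\beta$ and $C\ge1$ there is a finite metric space $(X,d)$, with all nonzero distances at least $1$, such that no $f\colon X\to\Wp(\R^2)$ satisfies
$$
C^{-1}d(x,y)^\alpha\le\dwp(f(x),f(y))\le C\,d(x,y)^\beta\qquad(x,y\in X).
$$
\end{itemize}
\end{theorem}

Section \ref{s:lift} contains the part of the proof that is special to dimension two. We show that Euclidean-valued maps of finite weighted Dirichlet energy lift through quotient maps of smooth normed spaces, with a constant \emph{independent of the weight}. No doubling or Muckenhoupt condition is available, so we do not use singular integrals. Instead we pass to harmonic coordinates and decompose functions along the level curves of one coordinate. The outcome is a linear inequality for planar flows which holds in every conformal metric (Corollary \ref{cor:linear}).

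Section \ref{s:W} reduces the nonlinear problem to this inequality. For $p>1$, two distant measures can be separated by a potential that is Lipschitz in some conformal metric. This metric depends on the pair, while we need one metric for many pairs. We obtain it by averaging the potentials over an expander placed inside $\ell_\infty$ (Claim \ref{claim:average}). Gaussian smoothing then turns the H\"older condition into a polynomial gain, which beats the logarithmic loss in Corollary \ref{cor:linear}.

Several of our tools have classical models. The coordinates are the continuous form of the rectangle tiling of a planar network \cite{BSST}. The quadratic estimate in Claim \ref{claim:accretive} is the usual one for accretive operators \cite{ADM}, and smoothness of the norm is used as in \cite{Pi,Xu}. Comparisons of Wasserstein distances with weighted negative Sobolev norms appear in \cite{Pe}. The use of expanders against uniformly continuous maps of balls is in the spirit of \cite{Oz}. The last step follows the smoothing and approximation scheme of metric cotype \cite{MN,GMN}.

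\subsection{Technical preliminaries}
We fix the terminology first.

\begin{definition}[Wasserstein space]
For $1\le p<\infty$, the space $\Wp(\R^d)$ consists of the Borel probability measures with finite $p$-th moment. Its metric is
$$
\dwp(\nu,\nu')=\Big(\inf_\gamma\int|z-z'|^p\dd\gamma(z,z')\Big)^{1/p},
$$
where $\gamma$ runs over the couplings of $\nu$ and $\nu'$. We use the same formula for finite measures of equal mass.
\end{definition}

The function $\dwp^p$ is jointly convex under mixtures, and dilations of $\R^d$ rescale $\dwp$. For these facts, Kantorovich duality and the Hopf--Lax formula, see \cite{Vi}. We write $\ip{u,\mu}=\int u\dd\mu$.

\begin{definition}[Snowflake universality]
A metric space is \emph{$\theta$-snowflake universal} if there is a constant $C$ such that, for every finite metric space $(X,d)$, the space $(X,d^\theta)$ embeds into it with bi-Lipschitz distortion at most $C$.
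\end{definition}

\begin{definition}[$K$-smooth norm]
A finite-dimensional normed space $(Y,|\cdot|)$ is \emph{$K$-smooth} if $\Phi=\frac12|\cdot|^2$ is differentiable and $\Phi'\colon Y\to Y^*$ is $K$-Lipschitz.
\end{definition}

In this case $|\Phi'(a)|=|a|$, so $K\ge1$. For $r\ge2$ the space $\ell_r^J$ is $(r-1)$-smooth, because the Hessian of $\Phi$ lies between $0$ and $(r-1)|\cdot|^2$.

\begin{definition}[Lift]
Let $\pi\colon Y\to H$ be a linear surjection. A \emph{lift} of an $H$-valued map $v$ is a $Y$-valued map $\tilde v$ with $\pi\tilde v=v$.
\end{definition}

For a vector-valued map, $|\nabla v|$ is the operator norm of the derivative. The notation $A\lesssim B$ means $A\le CB$. In Section \ref{s:lift} the constant $C$ is absolute. In Section \ref{s:W} it may depend on $p$, $\theta$ and $\varepsilon$.

\section{Weighted Sobolev maps in two dimensions}\label{s:lift}

Throughout this section $\T$ is a flat two-dimensional torus, $w$ is a smooth positive function on it, and all normed spaces are finite-dimensional. Our goal is the following.

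\begin{theorem}\label{thm:lift}
Let $Y$ be $K$-smooth, let $H$ be Euclidean, and let $\pi\colon Y\to H$ be linear. Assume that the image of the unit ball of $Y$ contains the unit ball of $H$. Then every smooth $v\colon\T\to H$ has a smooth lift $\tilde v$ with
$$
\int_\T w|\nabla\tilde v|^2\lesssim K^2\int_\T w|\nabla v|^2 .
$$
\end{theorem}

We will split $v$ into scales, lift each piece along a family of curves, and add up the lifts.

\subsection{Harmonic coordinates -- Two identities}

\begin{claim}\label{claim:coord}
There is a diffeomorphism of $\T$ onto a torus $\R^2/\Lambda$, with coordinates $(x,t)$, such that the lines $t=\mathrm{const}$ are closed and the following holds with $D=w^2$. For maps into any normed space,
$$
E(v):=\int\big(|v_t|^2+D|v_x|^2\big)\dd x\dd t
$$
agrees with $\int_\T w|\nabla v|^2$ up to a factor $2$. Moreover, there is a smooth function $y>0$ on $\R^2/\Lambda$ with $y_{tt}+(Dy)_{xx}=0$.
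\end{claim}

\begin{proof}
On the universal cover of $\T$ take a nonzero linear function with integer periods. Add a periodic function to it so that the sum $t$ solves $\operatorname{div}(w\nabla t)=0$. By the Hartman--Wintner theorem \cite{HW}, near a critical point $\nabla t$ is asymptotic to the gradient of a nonzero homogeneous harmonic polynomial of degree $k\ge2$. So the critical points are isolated and have index $1-k<0$. The Euler characteristic of $\T$ is zero, hence there are none.

Define $x$ by $\nabla x=w\nabla^\perp t$. The metric $\mathrm dx^2+\mathrm dt^2$ is periodic, hence complete. Thus $(x,t)$ is a covering of $\R^2$, that is, a diffeomorphism. It turns the deck transformations into the translations by a lattice $\Lambda$ with integer second coordinates. Such a lattice contains a nonzero horizontal vector. The derivatives of $v$ in the unit directions of $\nabla t$ and $\nabla x$ are $|\nabla t|v_t$ and $w|\nabla t|v_x$, and the Jacobian has modulus $w|\nabla t|^2$. This gives the statement on $E$.

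The elliptic operator $\partial_t^2+D\partial_x^2$ has index zero, and its kernel consists of the constants. So the kernel of its adjoint is spanned by one smooth function $y$. If $y$ changed sign, then some positive function would be orthogonal to $y$ and hence lie in the range, against the maximum principle. We may thus take $y\ge0$, and then $y>0$ by the strong maximum principle.
\end{proof}

Until the proof of Theorem \ref{thm:lift} is complete, we work in these coordinates. Integrals are taken with respect to $\mathrm dx\,\mathrm dt$, we write $\|f\|^2=\int|f|^2$, and functions are smooth unless stated otherwise. Put $Lu=-(u_x/y)_x$. For a scale $\tau>0$, which we often omit from the notation, put
\begin{gather*}
V=y/\tau,\qquad S=V-\partial_x^2,\qquad \|f\|_S^2=\int|f_x|^2+V|f|^2,\\
R=(I+\tau L)^{-1},\qquad \Delta=R(I-R),\qquad \hR f=S^{-1}(Vf),\qquad Zf=S^{-1}f_x .
\end{gather*}
These operators act on each circle $t=\mathrm{const}$ separately, and they do not commute with $\partial_t$. Both $R$ and $\hR$ preserve positivity and fix constants. They are symmetric with respect to $\mathrm dx$ and $V\mathrm dx$, respectively. Hence they are contractions of the corresponding $L^2$ spaces, with values in any normed space. Direct substitution gives
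\begin{equation}\label{eq:alg}
\begin{gathered}
(Zf)_x=Rf-f,\qquad (Rf)_x=VZf,\\
ZR=\hR Z,\qquad Z\partial_x=\hR-I,\qquad \tau\partial_\tau R=-\Delta .
\end{gathered}
\end{equation}
By the choice of $y$,
\begin{equation}\label{eq:V}
V_{tt}+(DV)_{xx}=0 .
\end{equation}
For real-valued or Euclidean-valued functions let $E(\cdot,\cdot)$ be the bilinear form of $E$, and set
$$
[u]_\tau^2=E(u)+\int DV|u|^2 .
$$
Both identities of this subsection come from \eqref{eq:V}.

\begin{claim}\label{claim:accretive}
If $u$ is Euclidean-valued and $z=u_x/V$, then
\begin{equation}\label{eq:bochner}
E(\tau Lu,u)=\int V|z_t|^2+DV|z_x|^2 .
\end{equation}
Consequently, every Euclidean-valued $v$ satisfies $E(Rv)\le E(v)$ and
\begin{equation}\label{eq:analysis}
\int_0^\infty[\Delta_\tau v]_\tau^2\,\frac{\mathrm d\tau}\tau\le\frac12E(v).
\end{equation}
\end{claim}

\begin{proof}
We may assume that $u$ is real-valued. Since $\tau Lu=-z_x$, integration by parts gives
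\begin{align*}
E(\tau Lu,u)&=\int z_t(Vz)_t+z_x(DVz)_x\\
&=\int Vz_t^2+DVz_x^2-\tfrac12\big(V_{tt}+(DV)_{xx}\big)z^2 .
\end{align*}
This is \eqref{eq:bochner}. Expanding $E(u+\tau Lu)$ with $u=Rv$ shows that $E(Rv)\le E(v)$. Finally, $Rv=\Delta v+R^2v$ and $\Delta v=\tau LR^2v$, so
$$
-\tau\partial_\tau E(Rv)=2E(\Delta v)+2E(\tau LR^2v,R^2v)\ge2[\Delta v]_\tau^2 .
$$
Integration in $\tau$ gives \eqref{eq:analysis}.
\end{proof}

We call $v$ \emph{balanced} if it has mean zero on every circle $t=\mathrm{const}$. Then $v=Lv_0$ for a smooth $v_0$. From $v-Rv=\tau RLv$ and $Rv=\tau^{-1}(I-R)v_0$ we obtain, for each $k\ge1$,
\begin{equation}\label{eq:limits}
E(v-R^kv)^{1/2}=O(\tau),\qquad E(R^kv)^{1/2}=O(1/\tau).
\end{equation}
Working coordinatewise, we get this for values in any normed space, and by the Poincar\'e inequality also in the $L^2$ norm. The constants here depend on all the data. They will only be used to pass to limits.

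Next we introduce the function $\eta$, which controls the commutators with $\partial_t$, and three weights:
$$
\eta=-S^{-1}V_t,\qquad M=DV^2+\tfrac12V\eta^2+\eta_x^2,\qquad q=S^{-1}M>0,\qquad Q=DV+\eta_t .
$$
For orientation, if $D=y=1$ then $\eta=0$ and $q=Q=1/\tau$.

\begin{claim}\label{claim:riccati}
We have $Q_{xx}=(V\eta)_t$ and $Q=q+\frac12\eta^2$. For real-valued $\rho$, and for Lipschitz $\chi$ with values in any normed space,
\begin{equation}\label{eq:hardy}
\int Q\rho^2\le8[\rho]_\tau^2,\qquad \int\frac{\eta_x^2}{Q}|\chi|^2\le\|\chi\|_S^2 .
\end{equation}
\end{claim}

\begin{proof}
Since $\eta_{xx}=V\eta+V_t$, equation \eqref{eq:V} gives $Q_{xx}=(V\eta)_t$. Hence
$$
SQ=DV^2-V_t\eta=DV^2+\eta S\eta=M+S(\tfrac12\eta^2),
$$
so $Q=q+\frac12\eta^2$. Using $\eta^2\le2Q$, we get
$$
\int Q\rho^2=\int DV\rho^2-2\eta\rho\rho_t\le\int DV\rho^2+\tfrac12Q\rho^2+4\rho_t^2,
$$
which proves the first inequality. For the second we may replace $\chi$ by $|\chi|$. Now $\eta_x^2/Q\le Sq/q$, and
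$$
\int \frac{Sq}{q}\chi^2=\|\chi\|_S^2-\int\Big(\chi_x-\frac{q_x}{q}\chi\Big)^2 .\qedhere
$$
\end{proof}

\subsection{One scale -- Arbitrary norms}
In this subsection $Y$ is any normed space. We start with two estimates for the ordinary differential operator $S$.

\begin{claim}\label{claim:ode}
\leavevmode
\begin{itemize}
\item[(a)] For $Y$-valued $F_1,F_2,F_3$,
$$
\big\|S^{-1}\big(\sqrt VF_1+(F_2)_x+\eta_xF_3\big)\big\|_S\lesssim\|F_1\|+\|F_2\|+\|\sqrt QF_3\| .
$$
\item[(b)] If $f$ is $Y$-valued and $|f|\le\rho$, then $|Zf|\le|Z\rho|+2\vartheta$ for a function $\vartheta\ge0$ with
$$
\int(M+VQ)\vartheta^2\lesssim\int Q(\rho+R\rho)^2 .
$$
\end{itemize}
\end{claim}

\begin{proof}
Fix $t$ and regard all functions as periodic functions of $x\in\R$. Since $V>0$, the equation $S\phi=0$ has positive Floquet solutions $\phi_-$ and $\phi_+$ with $\phi_-'>0>\phi_+'$. Normalize them by $\phi_-'\phi_+-\phi_-\phi_+'=1$. The functions $k_\pm=|\phi_\pm'|/\phi_\pm$ and $g=\phi_-\phi_+$ are periodic, and
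$$
g(k_-+k_+)=1,\qquad V=k_-^2+k_-' .
$$
The kernel of $S^{-1}$ is $\phi_-(\min\{x,x'\})\,\phi_+(\max\{x,x'\})$. In particular $|q_x|\le q/g$. For a continuous $\rho\ge0$ put
$$
A(x)=\phi_-(x)\int_x^\infty|\phi_+'|\rho,\qquad B(x)=\phi_+(x)\int_{-\infty}^x\phi_-'\rho .
$$
Integration by parts shows that $Z\rho=A-B$, and that $|Zf|\le A+B$ whenever $|f|\le\rho$. Furthermore,
$$
A_x=k_-A-gk_+\rho,\qquad B_x=-k_+B+gk_-\rho,\qquad R\rho=k_-A+k_+B .
$$

(a) We have
$$
(k_-A^2)_x=VA^2+(k_-A)^2-2(k_-A)(gk_+\rho)\ge VA^2-\rho^2 .
$$
Thus $\|\sqrt VA\|\le\|\rho\|$, and by symmetry the same holds for $B$. Taking $\rho=|f|$ and using $(Zf)_x=Rf-f$, we get $\|Zf\|_S\lesssim\|f\|$ for every normed target. The operator $\partial_xS^{-1}\sqrt V$ is adjoint to $-\sqrt VZ$, and $\hR$ is a contraction of $L^2(V)$. So also $\|S^{-1}\sqrt Vf\|_S\lesssim\|f\|$ for every normed target.

Let $F=\sqrt VF_1+(F_2)_x+\eta_xF_3$. By \eqref{eq:hardy}, every $Y^*$-valued $\chi$ satisfies
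$$
\Big|\int\ip{\chi,F}\Big|\le\|\chi\|_S\big(\|F_1\|+\|F_2\|+\|\sqrt QF_3\|\big).
$$
The choices $\chi=Z\psi$ and $\chi=S^{-1}\sqrt V\psi$, with $\|\psi\|\le1$, bound $(S^{-1}F)_x$ and $\sqrt VS^{-1}F$, respectively.

(b) Let $\vartheta=\min\{A,B\}$, so that $A+B=|Z\rho|+2\vartheta$. With $U=\rho+R\rho$ we have $\vartheta\le gU$ and $|\vartheta_x|\le U$. Therefore
\begin{align*}
\int Vq\vartheta^2&=\int k_-^2q\vartheta^2-k_-(q\vartheta^2)_x\le4\int qU^2,\\
\int M\vartheta^2&=\int Vq\vartheta^2+2q_x\vartheta\vartheta_x\le6\int qU^2 .
\end{align*}
It remains to note that $VQ\le Vq+M$ and $q\le Q$.
\end{proof}

The term $Z\rho$ left over in (b) is scalar, so we can treat it with \eqref{eq:bochner}.

\begin{claim}\label{claim:scalar}
For real-valued $\rho$ we have $[R\rho]_\tau^2+\int(M+VQ)(Z\rho)^2\lesssim[\rho]_\tau^2$.
\end{claim}

\begin{proof}
Assume that $[\rho]_\tau=1$, and put $u=R\rho$, $z=Z\rho$. Since $\rho=u-z_x$, identity \eqref{eq:bochner} gives
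$$
E(u)+E(z_x)+2\int Vz_t^2+2\int DVz_x^2=E(\rho)\le1 .
$$
Thus $[z_x]_\tau\le1$ and $[u]_\tau\le2$. Also $\int DV^2z^2=\int Du_x^2\le1$, and $\|\eta z_x\|\lesssim1$ by \eqref{eq:hardy}.

Differentiating $u_x=Vz$ in $t$, we find $zS\eta=Vz_t-u_{xt}$. Hence
$$
\Big|\int z^2\eta S\eta\Big|=\Big|\int V\eta zz_t+(\eta z)_xu_t\Big|\le\|\eta z\|_S .
$$
For Lipschitz $\chi$ and smooth $\psi$, both real-valued, integration by parts gives
\begin{equation}\label{eq:cacc}
\|\chi\psi\|_S^2=\int\chi^2\psi S\psi+\chi_x^2\psi^2 .
\end{equation}
With $\chi=z$ and $\psi=\eta$ this yields $\|\eta z\|_S\lesssim1$. So $\sqrt V\eta z$ and $\eta_xz=(\eta z)_x-\eta z_x$ are bounded in $L^2$, and $\int Mz^2\lesssim1$. Finally,
$$
\int VQz^2=\int DV^2z^2+z^2\eta S\eta-2V\eta zz_t\lesssim1 .\qedhere
$$
\end{proof}

We will have no control of the $x$-derivatives of our lifts. The following norm asks for such control only of a scalar majorant.

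\begin{definition}[Norm at scale $\tau$]
For $Y$-valued $f$ put
$$
\cN_\tau(f)=\|f_t\|+\inf\big\{[\rho]_\tau \,\big|\, \rho\text{ is smooth and }\rho\ge|f|\big\}.
$$
\end{definition}

This is a norm, it is continuous in the $C^1$ topology, and
\begin{equation}\label{eq:compare}
\cN_\tau\le\cN_\sigma\le\sqrt{\tau/\sigma}\,\cN_\tau\qquad(\sigma\le\tau).
\end{equation}

\begin{claim}\label{claim:onescale}
For $Y$-valued $f$,
$$
\cN_\tau(Rf)+\|\sqrt Qf\|+\|\sqrt{VQ}\,Zf\|+\|\sqrt V(Zf)_t\|\lesssim\cN_\tau(f).
$$
Moreover, for all $\sigma,\tau>0$,
\begin{equation}\label{eq:orth}
\cN_\tau(\Delta_\tau\Delta_\sigma f)\lesssim\min\{\sigma/\tau,\tau/\sigma\}^{1/2}\,\cN_\sigma(f).
\end{equation}
\end{claim}

\begin{proof}
Let $|f|\le\rho$ with $\|f_t\|+[\rho]_\tau\le1$, and put $z=Zf$. Then $|Rf|\le R\rho$ and $|z_x|\le\rho+R\rho$. Claims \ref{claim:riccati}, \ref{claim:ode}(b) and \ref{claim:scalar} give
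$$
[R\rho]_\tau+\|\sqrt Qf\|+\|\sqrt Qz_x\|+\|\sqrt{M+VQ}\,z\|\lesssim1 .
$$
Differentiating $Sz=f_x$ in $t$, we get
$$
Sz_t=f_{xt}+zS\eta=V\eta z+(f_t-\eta_xz)_x+\eta_xz_x .
$$
So $\|z_t\|_S\lesssim1$ by Claim \ref{claim:ode}(a). As $(Rf)_t=f_t+z_{xt}$, the first assertion follows. For \eqref{eq:orth}, combine it with \eqref{eq:compare} and
$$
\Delta_\tau\Delta_\sigma=\frac\sigma\tau(I-R_\tau)^2R_\sigma^2=\frac\tau\sigma R_\tau^2(I-R_\sigma)^2 .\qedhere
$$
\end{proof}

\subsection{All scales -- Smooth norms}
We now prove a converse of \eqref{eq:analysis} for smooth targets.

\begin{proposition}\label{prop:synthesis}
If $Y$ is $K$-smooth and $v$ is a balanced $Y$-valued function, then
$$
E(v)\lesssim K^2\mathcal I,\qquad\text{where}\quad\mathcal I=\int_0^\infty\cN_\tau(\Delta_\tau v)^2\,\frac{\mathrm d\tau}\tau .
$$
\end{proposition}

\begin{proof}
We may assume that $\mathcal I<\infty$. Put
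$$
b(\tau)=\cN_\tau(\Delta_\tau v)+\int_\tau^\infty\sqrt{\tau/\sigma}\,\cN_\sigma(\Delta_\sigma v)\frac{\mathrm d\sigma}\sigma .
$$
By Young's inequality $\int b^2\dd\tau/\tau\lesssim\mathcal I$. At scale $\tau$ define
$$
z=ZRv,\qquad e=Z\Delta v,\qquad \hat z=\hR z=z-e .
$$
A superscript will indicate the scale when needed. By \eqref{eq:alg},
$$
Vz=(R^2v)_x,\qquad z_x=-\Delta v,\qquad \hat z_x=-R\Delta v,\qquad \hat z_{xx}=-Ve,\qquad \tau\partial_\tau(Vz)=-2Ve .
$$
The last relation and \eqref{eq:limits} give $z^\tau=2\int_\tau^\infty(\tau/\sigma)e^\sigma\dd\sigma/\sigma$. Since $V$ is proportional to $1/\tau$, Claim \ref{claim:onescale} now yields
\begin{equation}\label{eq:b}
\|\sqrt Qz_x\|+\|\sqrt Q\hat z_x\|+\|\sqrt{VQ}\,e\|+\|\sqrt Vz_t\|+\|\sqrt V\hat z_t\|\lesssim b .
\end{equation}
One more quantity will appear, namely $X(\tau)=\|\sqrt V\eta z\|$. We estimate it together with the $x$-part of the energy.

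\smallskip
\emph{Step 1: we show that}
\begin{equation}\label{eq:step1}
\int D|v_x|^2+\int_0^\infty X^2\frac{\mathrm d\tau}\tau\lesssim K\mathcal I .
\end{equation}
Consider
$$
\cE(\tau)=\int VQ\,\Phi(z)=\int\frac{\tau Q}y\,\Phi\big((R^2v)_x\big).
$$
For any $h$ we have $(\hR h)_t=\hR\big(h_t+(h-\hR h)y_t/y\big)$. Since $\eta=-\hR(y_t/y)$, the function $\eta_t$ is bounded uniformly in $\tau$. Thus $\tau Q=Dy+O(\tau)$, and by \eqref{eq:limits}
$$
\cE(0+)=\tfrac12\int D|v_x|^2,\qquad \cE(\infty)=0 .
$$
Put $\xi=\hR\eta$. Differentiating $S(\tau\eta)=-y_t$ in $\tau$ gives $\partial_\tau(\tau\eta)=\xi$, so $\partial_\tau(\tau Q)=\xi_t$. Therefore
$$
-\tau\cE'=2\int VQ\ip{\Phi'(z),e}-\int V\xi_t\Phi(z)=:2T_1+T_2 .
$$

In $T_1$ we replace $\Phi'(z)$ by $\Phi'(\hat z)$, at the cost $K\int VQ|e|^2$. Almost everywhere,
$$
V\ip{\Phi'(\hat z),e}=-\ip{\Phi'(\hat z),\hat z_{xx}}\le-\Phi(\hat z)_{xx}+K|\hat z_x|^2 .
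$$
Since $Q_{xx}=(V\eta)_t$,
$$
-\int Q\,\Phi(\hat z)_{xx}=\int V\eta\ip{\Phi'(\hat z),\hat z_t}\le\big(X+\|\sqrt V\eta e\|\big)\|\sqrt V\hat z_t\| .
$$
By \eqref{eq:b} we conclude that $T_1\lesssim Kb^2+Xb$.

In $T_2$ we integrate by parts in $t$ and use
$$
-V_t\xi=\xi S\eta=V\eta^2-(\xi\eta_x-\eta\xi_x)_x .
$$
With $\chi=|z|$ this gives
\begin{equation}\label{eq:T2}
T_2=-\tfrac12X^2-\int\chi\chi_x\xi\eta_x+\int\chi\chi_x\eta\xi_x+\int V\xi\ip{\Phi'(z),z_t}.
\end{equation}
By Jensen's inequality $\xi^2\le S^{-1}(V\eta^2)\le2Q$. Hence $\sqrt Q\chi_x$, $\eta\chi_x$ and $\xi\chi_x$ all have norm $\lesssim b$. By \eqref{eq:cacc},
$$
\|\chi\xi\|_S^2=\int V\chi^2\xi\eta+\chi_x^2\xi^2\le X\|\chi\xi\|_S+\|\xi\chi_x\|^2,
$$
so $\|\chi\xi\|_S\lesssim X+b$. The three integrals in \eqref{eq:T2} are bounded in absolute value by
$$
\|\sqrt Q\chi_x\|\,\|\chi\xi\|_S,\qquad \|\eta\chi_x\|\big(\|\chi\xi\|_S+\|\xi\chi_x\|\big),\qquad \|\chi\xi\|_S\|\sqrt Vz_t\|,
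$$
where the first bound uses \eqref{eq:hardy}. Each of these is $\lesssim b(X+b)$. Altogether
$$
-\tau\cE'+\tfrac14X^2\lesssim Kb^2,
$$
and integration against $\mathrm d\tau/\tau$ proves \eqref{eq:step1}.

\smallskip
\emph{Step 2: we estimate $a=v_t$.} This function is balanced. We have $Ra-R^2a=\Delta a=-(ZRa)_x$ and $(R^2a)_x=VZRa$. Hence
$$
-\tau\partial_\tau\int\Phi(Ra)=\int\ip{\Phi'(Ra),\Delta a}\le K\|\Delta a\|^2+\int\ip{\Phi'(R^2a)_x,ZRa}\le K\|ZRa\|_S^2 .
$$
As $ZRa=S^{-1}(VZa)$, Claim \ref{claim:ode}(a) and \eqref{eq:limits} give
\begin{equation}\label{eq:step2}
\|v_t\|^2\lesssim K\int_0^\infty\|\sqrt VZ(v_t)\|^2\,\frac{\mathrm d\tau}\tau .
\end{equation}
We split $v$ into $R^2v$ and $v-R^2v$. From $zS\eta=S(\eta z)+(\eta z_x)_x+\eta_xz_x$ we get
$$
Z\partial_t(R^2v)=S^{-1}(Vz)_t=-\eta z+S^{-1}\big(Vz_t-(\eta z_x)_x-\eta_xz_x\big).
$$
By Claim \ref{claim:ode}(a) and \eqref{eq:b}, this has norm $\lesssim X+b$ in $L^2(V)$. For the other part,
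$$
v-R_\tau^2v=2\int_0^\tau R_\sigma\Delta_\sigma v\,\frac{\mathrm d\sigma}\sigma=-2\int_0^\tau(\hat z^\sigma)_x\frac{\mathrm d\sigma}\sigma .
$$
Since $Z\partial_x=\hR-I$, estimate \eqref{eq:b} shows that
$$
\|\sqrt VZ\partial_t(v-R^2v)\|\lesssim\int_0^\tau\sqrt{\sigma/\tau}\,b(\sigma)\frac{\mathrm d\sigma}\sigma .
$$
Insert both bounds into \eqref{eq:step2}. Young's inequality and \eqref{eq:step1} give $\|v_t\|^2\lesssim K^2\mathcal I$.
\end{proof}

\subsection{Lifting -- An inequality for planar flows}
It remains to lift the single pieces. This is a one-dimensional problem.

\begin{proof}[Proof of Theorem \ref{thm:lift}]
We may assume that $v$ is not constant. Fix $\delta>0$ and write $|h|_\delta=(|h|^2+\delta^2)^{1/2}$ for $h\in H$. Near each point of $H$ there is an affine right inverse of $\pi$ whose norm is at most $|\cdot|_\delta$. A partition of unity gives a smooth $\lambda\colon H\to Y$ with $\pi\lambda(h)=h$ and $|\lambda(h)|\le|h|_\delta$.

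Given a smooth $H$-valued $u$, put $\kappa=3|u_t|_\delta/|u|_\delta>0$, and let $f$ be the unique bounded solution of
$$
f_t+\kappa f=F:=\lambda(u_t)+\kappa\lambda(u).
$$
Explicitly,
$$
f(x,t)=\int_0^\infty\exp\Big(-\int_0^r\kappa(x,t-r')\dd r'\Big)F(x,t-r)\dd r .
$$
So $f$ is smooth and $\Lambda$-periodic, and it depends smoothly on any parameter in $u$. By uniqueness $\pi f=u$. We have $|F|\le4|u_t|_\delta\le(\partial_t+\kappa)(2|u|_\delta)$, and the kernel above is positive. Therefore
\begin{equation}\label{eq:curve}
|f|\le2|u|_\delta,\qquad |f_t|\le10|u_t|_\delta .
\end{equation}

Write $v$ as the sum of a function of $t$ and a balanced function. The two summands are $E$-orthogonal. The above construction lifts the first one to a function of $t$, whose energy is controlled by \eqref{eq:curve}. So we may assume that $v$ is balanced.

Fix $T>1$. For $\sigma\in[1/T,T]$ let $f_\sigma$ be the above lift of $\Delta_\sigma v$. By \eqref{eq:curve},
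$$
\cN_\sigma(f_\sigma)\lesssim[\Delta_\sigma v]_\sigma+o(1)\qquad(\delta\to0),
$$
uniformly in this range of $\sigma$. The function $v^T=6\int_{1/T}^T\Delta_\sigma f_\sigma\dd\sigma/\sigma$ is smooth and balanced. If $\delta$ is small, then Proposition \ref{prop:synthesis}, \eqref{eq:orth}, Young's inequality and \eqref{eq:analysis} give $E(v^T)\lesssim K^2E(v)$.

Finally, $6\Delta_\sigma^2=\sigma\partial_\sigma(2R_\sigma^3-3R_\sigma^2)$, so $E(v-\pi v^T)\to0$ as $T\to\infty$ by \eqref{eq:limits}. For large $T$ we lift this remainder by a fixed linear right inverse of $\pi$ and add it to $v^T$.
\end{proof}

Only the following consequence will be used in the next section.

\begin{corollary}\label{cor:linear}
For every $n\ge2$ there are sign vectors $\epsilon^1,\dots,\epsilon^J\in\{-1,1\}^n$ with the following property. Let $\mu_1,\dots,\mu_n$ be signed measures and $w_1,\dots,w_J$ positive measures on $\R^2$, all finite and compactly supported, such that
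$$
\Big|\sum_{i=1}^n\epsilon^j_i\ip{h,\mu_i}\Big|\le\int|\nabla h|\dd w_j\qquad(h\in C^\infty(\R^2),\ 1\le j\le J).
$$
Let $\varrho>0$ be continuous, and let $u\colon\R^2\to\ell_2^n$ be locally Lipschitz with $|\nabla u|\le\varrho$ almost everywhere. Then
$$
\sum_{i=1}^n\ip{u_i,\mu_i}\lesssim\log n\cdot\max_j\int\varrho\dd w_j .
$$
\end{corollary}

\begin{proof}
Choose $J=Cn^3$ independent uniform sign vectors, with $C$ a large integer. For a unit vector $\zeta\in\ell_2^n$, the variable $|\ip{\epsilon^j,\zeta}|$ lies in $[0,\sqrt n]$ and has mean at least $1/\sqrt3$. Apply Hoeffding's inequality on a $1/(4\sqrt n)$-net of the sphere. It gives a choice for which $\frac1J\sum_j|\ip{\epsilon^j,\zeta}|\ge\frac12$ on the net, and hence
$$
\frac1J\sum_j|\ip{\epsilon^j,\zeta}|\ge\frac14|\zeta|\qquad(\zeta\in\ell_2^n).
$$
Let $Y=\ell_r^J$ with $r=2+\log J$, so that $\|\cdot\|_\infty\le\|\cdot\|_r\le3\|\cdot\|_\infty$. Put $\pi(a)=\frac{12}J\sum_ja_j\epsilon^j$. Comparing support functions, we see that $\pi$ satisfies the hypothesis of Theorem \ref{thm:lift}, with $K\lesssim\log n$.

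Cut off $u$ away from the supports of the measures, enlarge $\varrho$ there, and regard a large square as a torus. At the cost of a factor $2$ we may assume that $\varrho$ is smooth. Convolve $u$, $\mu_i$ and $w_j$ with a mollifier of small radius, and keep the notation. The hypothesis on the measures is preserved, and now $|\nabla u|\le2\varrho$. For $\delta>0$ put $\bar w=\delta+\frac1J\sum_jw_j$, and let $\tilde u$ be the lift of $u$ for the weight $\bar w/\varrho$. Then
\begin{align*}
\sum_i\ip{u_i,\mu_i}&=\frac{12}J\sum_{j}\sum_i\epsilon_i^j\ip{\tilde u_j,\mu_i}\le12\int|\nabla\tilde u|\,\bar w\\
&\le12\Big(\int|\nabla\tilde u|^2\frac{\bar w}\varrho\Big)^{1/2}\Big(\int\varrho\bar w\Big)^{1/2}\lesssim\log n\int\varrho\bar w .
\end{align*}
Let $\delta$ and the radius of the mollifier tend to zero.
\end{proof}

\section{Metric study of $\Wp(\R^2)$}\label{s:W}

We now return to Wasserstein spaces. The first two subsections produce the functions $u$ and $\varrho$ to which Corollary \ref{cor:linear} will be applied. For $p=1$ one can simply take $\varrho=1$, so the work concerns $p>1$. In that case we write $p'=p/(p-1)$.

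\subsection{One pair of measures -- Potentials}
Fix a finitely supported probability measure $\omega$ on $\R^2$. Let $\cB$ be the convex set of finitely supported probability measures $\nu$ with $\dwp(\nu,\omega)\le1$. No constant below depends on $\omega$.

\begin{definition}[Gauge]
A \emph{gauge} is a function $s\colon\supp\omega\to(0,\infty)$. We write $\|s\|=\|s\|_{L^p(\omega)}$ and
$$
d_s(z)=\min\big\{s(z_0)+|z-z_0| \,\big|\, z_0\in\supp\omega\big\}\qquad(z\in\R^2).
$$
\end{definition}

The function $d_s$ is positive and $1$-Lipschitz. Integrating over an optimal coupling, we get
\begin{equation}\label{eq:ds}
\|d_s\|_{L^p(\nu)}\le\|s\|+\dwp(\nu,\omega).
\end{equation}

\begin{definition}[Traffic measure]
For $\nu,\nu'\in\cB$ fix an optimal coupling $\gamma$. The \emph{traffic measure} $w_{\nu,\nu'}$ is given by
$$
\ip{h,w_{\nu,\nu'}}=\int\!\!\int_0^1h\big((1-t)z+tz'\big)\,|z-z'|\dd t\dd\gamma(z,z').
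$$
\end{definition}

If $u$ is locally Lipschitz and $|\nabla u|\le\varrho$ almost everywhere, with $\varrho$ continuous, then
\begin{equation}\label{eq:traffic1}
|\ip{u,\nu-\nu'}|\le\int\varrho\dd w_{\nu,\nu'} .
\end{equation}
The displacement interpolants of $\nu$ and $\nu'$ lie within distance $2$ of $\omega$. So H\"older's inequality and \eqref{eq:ds} give
\begin{equation}\label{eq:traffic2}
\int d_s^{\,p-1}\dd w_{\nu,\nu'}\le(2+\|s\|)^{p-1}\,\dwp(\nu,\nu').
\end{equation}
Conversely, distant measures are separated by a function whose gradient is bounded by some $d_s^{\,p-1}$.

\begin{claim}\label{claim:potential}
For $\varepsilon>0$ there is $c=c(p,\varepsilon)>0$ with the following property. If $\nu,\nu'\in\cB$ and $\dwp(\nu,\nu')\ge\varepsilon$, then there are a Lipschitz function $u$ and a gauge $s$ with
$$
\|s\|\le1,\qquad|\nabla u|\le d_s^{\,p-1},\qquad\ip{u,\nu-\nu'}>c .
$$
\end{claim}

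\begin{proof}
For $p=1$ this is Kantorovich duality. Let $p>1$ and $\delta=(\varepsilon/4)^p$. The measure $\nu+\delta\omega$ is within distance $\varepsilon/4$ of $(1+\delta)\nu$, and likewise for $\nu'$. Hence $\dwp(\nu+\delta\omega,\nu'+\delta\omega)\ge\varepsilon/2$.

For a bounded Lipschitz function $\phi_0$ consider the Hopf--Lax semigroup
$$
\phi_t(z)=\inf_{z'}\Big(\phi_0(z')+\frac{|z-z'|^p}{p\,t^{p-1}}\Big).
$$
It is Lipschitz and satisfies $\partial_t\phi_t=-|\nabla\phi_t|^{p'}/p'$ almost everywhere. By Kantorovich duality we can choose $\phi_0$ so that
$$
\ip{\phi_1,\nu+\delta\omega}-\ip{\phi_0,\nu'+\delta\omega}\ge c_0:=\frac{(\varepsilon/2)^p}{2p}.
$$
Put $G=\phi_0-\phi_1\ge0$ and $U=3\int_{1/3}^{2/3}\phi_t\dd t$. Since $\phi_1\le U\le\phi_0$,
$$
\ip{U,\nu-\nu'}\ge c_0+\delta\ip{G,\omega}.
$$
For almost every $z$ and every $z_0$, Jensen's inequality and the semigroup property give
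$$
|\nabla U(z)|^{p'}\le3p'\big(\phi_{1/3}(z)-\phi_{2/3}(z)\big)\lesssim G(z_0)+|z-z_0|^p .
$$
Let $T=1+\ip{G,\omega}$ and $s=((1+G)/T)^{1/p}$. Then $\|s\|=1$ and $|\nabla U|\le C_pT\,d_s^{\,p-1}$. The function $u=U/(C_pT)$ satisfies $\ip{u,\nu-\nu'}\ge\min\{c_0,\delta\}/C_p$.
\end{proof}

\subsection{Many pairs of measures -- Averaging over an expander}
If we use Claim \ref{claim:potential} for $n$ pairs, then a common gauge may have norm $n^{1/p}$, which is far too large. The next claim shows that averaging a family of potentials with mean zero makes the gauges as small as we like.

\begin{definition}[$\lambda$-averaging operator]
Let $\Sigma$ be a finite set with the uniform probability measure. A symmetric stochastic matrix $P$ on $\Sigma$ is \emph{$\lambda$-averaging} if $P-\Ex$ has norm at most $\lambda$ on $L^2(\Sigma)$.
\end{definition}

\begin{claim}\label{claim:average}
For $\kappa\in(0,1)$ there is $\lambda=\lambda(p,\kappa)>0$ with the following property. Let $P$ be $\lambda$-averaging on $\Sigma$. Let $u_v$ be Lipschitz functions and $s_v$ gauges ($v\in\Sigma$) such that
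$$
\Ex_vu_v=0,\qquad\|s_v\|\le1,\qquad|\nabla u_v|\le d_{s_v}^{\,p-1},
$$
and put $U_v=\sum_{v'}P_{vv'}u_{v'}$. Then there are gauges $s'_v$ with $\Ex_v\|s'_v\|^p\le\kappa^p$ such that, for every $v$ and every gauge $s\ge s_v'$, some locally Lipschitz function $U^*$ satisfies
$$
|U^*-U_v|\lesssim\kappa\,d_s^{\,p},\qquad|\nabla U^*|\lesssim d_s^{\,p-1}.
$$
The implied constants depend only on $p$.
\end{claim}

\begin{proof}
For $p=1$ take $s_v'=\kappa$ and $U^*=U_v$. Let $p>1$, and let $\lambda'$ be a positive upper bound for the norm of $P-\Ex$ on $L^{p'}(\Sigma)$. By the Riesz--Thorin theorem we can take $\lambda'<1$ as small as we wish by decreasing $\lambda$.

For $z_0\in\supp\omega$ define $r=r(z_0)$ and $\beta_v=\beta_v(z_0)$ by
$$
r^p=\Ex_vs_v(z_0)^p,\qquad\beta_v^{p-1}=\Big|\sum_{v'}P_{vv'}s_{v'}(z_0)^{p-1}-\Ex_{v'}s_{v'}(z_0)^{p-1}\Big| .
$$
Then $\|r\|\le1$ and $\Ex_v\beta_v^p\le\lambda'r^p$. Averaging the gradient bounds, we get
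\begin{equation}\label{eq:slope}
|\nabla U_v(z)|\lesssim\big(r+\beta_v+|z-z_0|\big)^{p-1}.
\end{equation}
The term $r$ is not small, but it matters only in the disc $B(z_0,r)$. There we use cancellation.

Let $b_v=b_v(z_0)$ be the oscillation of $U_v$ on the closed disc $B(z_0,r)$. For $z$ in this disc, the function $v\mapsto u_v(z)-u_v(z_0)$ has mean zero and is bounded in absolute value by $r(s_v(z_0)+r)^{p-1}$. Its norm in $L^{p'}(\Sigma)$ is thus $\lesssim r^p$, and so
$$
\Ex_v|U_v(z)-U_v(z_0)|\lesssim\lambda'r^p .
$$
Let $\iota=(\lambda')^{1/3}$. Sum this estimate over an $\iota r$-net of the disc with $\lesssim\iota^{-2}$ points, and use \eqref{eq:slope} between the points of the net. We obtain
$$
\Ex_vb_v\lesssim(\iota^{-2}\lambda'+\iota)\,r^p=2\iota r^p .
$$
Put $s'_v=\beta_v+(b_v/\kappa)^{1/p}+\lambda'$. If $\lambda'$ is small enough, then $\Ex_v\|s_v'\|^p\le\kappa^p$.

Now let $s\ge s'_v$ and $z\in\R^2$, and choose $z_0$ with $d:=d_s(z)=s(z_0)+|z-z_0|$. We claim that the oscillation of $U_v$ on $B(z,\kappa d)$ is $\lesssim\kappa d^p$. This disc lies in $B(z_0,2d)$. If $r(z_0)\ge2d$, then the oscillation is at most $b_v(z_0)\le\kappa s(z_0)^p\le\kappa d^p$. Otherwise \eqref{eq:slope} and $\beta_v(z_0)\le d$ give $|\nabla U_v|\lesssim d^{p-1}$ on the disc, and the claim follows again.

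Finally, take a smooth probability density $\varphi$ supported in the unit disc, and set
$$
U^*(z)=\int U_v(z')\,\varphi\Big(\frac{z'-z}{\kappa d_s(z)}\Big)\frac{\mathrm dz'}{(\kappa d_s(z))^2}.
$$
The kernel has integral $1$. Since $d_s$ is $1$-Lipschitz, its gradient in $z$ is $\lesssim(\kappa d_s(z))^{-3}$. Both required bounds now follow from the oscillation estimate.
\end{proof}

\subsection{H\"older maps -- Proof of the main theorem}
We now combine the two parts of the argument.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the statement fails for some $p$, $\theta$ and $\varepsilon$. Let $n$ be large, put $m=n$ and $\kappa=1/n$, and take $\lambda$ from Claim \ref{claim:average}.

\smallskip
\emph{Step 1: the grid.} There are arbitrarily large regular graphs $\Gamma$, of a degree depending only on $\lambda$, whose random walk matrix is $\lambda$-averaging \cite{LPS}. Let $\Sigma=\Gamma\times\Gamma$, and let $P$ be the tensor square of this matrix. It is again $\lambda$-averaging. Call $v=(\alpha,\beta)\in\Sigma$ \emph{good} if $\dist(\alpha,\beta)\ge n$. Choose $\Gamma$ so large that at least half of the elements of $\Sigma$ are good. Put $\bar v=(\beta,\alpha)$ and
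$$
h_v=\Big(1-\frac{\dist(\alpha,\cdot)}n\Big)_+-\Big(1-\frac{\dist(\beta,\cdot)}n\Big)_+\in\ell_\infty(\Gamma).
$$
Then $h_{\bar v}=-h_v$ and $\|h_v\|_\infty\le1$, with equality if $v$ is good. Also $\|h_v-h_{v'}\|_\infty\le2/n$ whenever $P_{vv'}>0$.

Let $N=n|\Gamma|$, and let $f\colon G_n^N\to\Wp(\R^2)$ violate the conclusion of the theorem. After approximating its values, rescaling and halving $\varepsilon$, we may assume that the values are finitely supported. Extend $f$ to $\R^N$ by rounding each coordinate to a nearest grid value. The extension takes finitely many values, and
\begin{equation}\label{eq:holder}
\dwp(f(x),f(y))\le\big(\|x-y\|_\infty+1/n\big)^\theta\qquad(x,y\in\R^N).
\end{equation}
With $\omega=f(0)$, all values of $f$ belong to $\cB$.

\smallskip
\emph{Step 2: smoothing.} Let $g$ be a standard Gaussian vector in $\R^n$. For $\mathbf v=(v_1,\dots,v_n)\in\Sigma^n$ and $a\in\R^n$ put
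$$
f_{\mathbf v}(a)=f(a_1h_{v_1},\dots,a_nh_{v_n}),\qquad F_{\mathbf v}(a)=\Ex_gf_{\mathbf v}(a+\sigma g)\in\cB .
$$
Here $\sigma=\sigma_0/\sqrt{\log n}$, and $\sigma_0=\sigma_0(p,\theta,\varepsilon)\in(0,1)$ is so small that for large $n$
$$
\dwp^p\big(F_{\mathbf v}(a),f_{\mathbf v}(a)\big)\le\Ex_g\big(\sigma\|g\|_\infty+1/n\big)^{\theta p}\le(\varepsilon/4)^p .
$$
The map $F_{\mathbf v}$ is smooth, and its partial derivatives are the signed measures
\begin{equation}\label{eq:mu}
\mu_i=\partial_iF_{\mathbf v}(a)=\sigma^{-1}\,\Ex_g\big[g_i\,f_{\mathbf v}(a+\sigma g)\big].
\end{equation}
From now on $(a,\mathbf v)$ is uniformly distributed in $[-1,1]^n\times\Sigma^n$.

\smallskip
\emph{Step 3: each partial derivative is large.} Fix $i$, and fix $a_k,v_k$ for $k\ne i$. For $v\in\Sigma$ let $\nu_v^\pm$ be the value of $F_{\mathbf v}(a)$ at $v_i=v$ and $a_i=\pm1$. These measures have three properties.
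\begin{itemize}
\item[(1)] $\nu_{\bar v}^\pm=\nu_v^\mp$, by the symmetry of $g_i$.
\item[(2)] If $v$ is good, then $\dwp(\nu_v^+,\nu_v^-)\ge\varepsilon/2$, because before smoothing the two grid points are at distance $2$.
\item[(3)] If $P_{vv'}>0$, then $\dwp(\nu_v^\pm,\nu_{v'}^\pm)\lesssim n^{-\theta}$, by \eqref{eq:holder}.
\end{itemize}
For good $v$, Claim \ref{claim:potential} provides $u_v$ and $s_v$ with $\ip{u_v,\nu_v^+-\nu_v^-}>c$. By (1) we may choose them so that $u_{\bar v}=-u_v$. For the other $v$ put $u_v=0$ and $s_v=1$. All measures in question are supported in one finite set. By compactness, finitely many potentials suffice for all values of the fixed variables, so the choices can be made measurably.

Apply Claim \ref{claim:average} to this family, and write $U_i=U_{v_i}$ and $s_i=s'_{v_i}$. These do not depend on $a_i$. By (3), \eqref{eq:traffic1} and \eqref{eq:traffic2}, for large $n$,
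$$
\Ex_v\ip{U_v,\nu_v^+-\nu_v^-}\ge\Ex_v\ip{u_v,\nu_v^+-\nu_v^-}-Cn^{-\theta}\ge c/4 .
$$
Since $\nu_{v_i}^+-\nu_{v_i}^-=\int_{-1}^1\mu_i\dd a_i$, it follows that
\begin{equation}\label{eq:lower}
\Ex\sum_{i=1}^n\ip{U_i,\mu_i}\ge\frac{cn}8 .
\end{equation}
Moreover, the common gauge $s=s_1+\dots+s_n$ satisfies $\Ex\|s\|^p\le(n\kappa)^p=1$.

\smallskip
\emph{Step 4: signed sums of the derivatives are small.} Fix $(a,\mathbf v)$, and let $\epsilon^j$ be one of the sign vectors of Corollary \ref{cor:linear}. Write $g=g^\perp+\zeta\epsilon^j/\sqrt n$ with $g^\perp$ orthogonal to $\epsilon^j$. Then $\zeta$ is a standard Gaussian variable independent of $g^\perp$. Put $\nu=f_{\mathbf v}(a+\sigma g)$ and $\nu'=f_{\mathbf v}(a+\sigma g^\perp)$. By \eqref{eq:mu},
$$
\sum_i\epsilon_i^j\mu_i=\frac{\sqrt n}\sigma\,\Ex_g\big[\zeta(\nu-\nu')\big].
$$
By \eqref{eq:traffic1}, the hypothesis of Corollary \ref{cor:linear} holds with $w_j=\sigma^{-1}\sqrt n\,\Ex_g[\,|\zeta|\,w_{\nu,\nu'}]$. We have $\dwp(\nu,\nu')\le(\sigma|\zeta|/\sqrt n+1/n)^\theta$, so \eqref{eq:traffic2} gives
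$$
\int d_s^{\,p-1}\dd w_j\lesssim\sigma^{-1}n^{(1-\theta)/2}(2+\|s\|)^{p-1}.
$$

Let $U_i^*$ be the approximation of $U_i$ given by Claim \ref{claim:average} for the common gauge $s$. The map $(U_1^*,\dots,U_n^*)$ into $\ell_2^n$ has derivative of norm $\lesssim\sqrt n\,d_s^{\,p-1}$. Hence Corollary \ref{cor:linear} yields
$$
\sum_i\ip{U_i^*,\mu_i}\lesssim\sigma^{-1}n^{1-\theta/2}(2+\|s\|)^{p-1}\log n .
$$
On the other hand, by \eqref{eq:mu} and \eqref{eq:ds},
$$
\sum_i|\ip{U_i-U_i^*,\mu_i}|\lesssim n\kappa\,\sigma^{-1}(1+\|s\|)^p=\sigma^{-1}(1+\|s\|)^p .
$$
Add these two estimates, take expectations and compare with \eqref{eq:lower}. We obtain
$$
1\lesssim n^{-\theta/2}(\log n)^{3/2},
$$
which is false for large $n$.
\end{proof}

\subsection{Consequences -- Snowflake, quasisymmetric and coarse embeddings}
For part (iii) of Theorem \ref{thm:cons} we need Ne\v set\v ril's theorem \cite{Ne} that the finite ordered metric spaces form a Ramsey class. Applied to pairs, one distance after another, it gives the following. For every finite metric space $X$ and every $k$ there is a finite metric space $X'$ such that, for each $k$-colouring of the pairs of $X'$, there is an isometric copy of $X$ in $X'$ on which the colour of a pair depends only on its distance.

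\begin{proof}[Proof of Theorem \ref{thm:cons}]
(i) After rescaling, an embedding of the $\theta$-snowflake of $G_m^N$ with distortion $C$ satisfies the hypothesis of Theorem \ref{thm:main}, and keeps points at distance $2$ at least $1/C$ apart. This is impossible for suitable $m$ and $N$.

(ii) A quasisymmetric embedding of a bounded connected space is H\"older continuous, and so is its inverse \cite[Chapter 11]{He}. The unit ball of $c_0$ contains all the grids $G_m^N$, so Theorem \ref{thm:main} applies.

(iii) We may assume that $\alpha\le1$. Let $G=G_m^N$ be the grid of Theorem \ref{thm:main} for $\theta=\alpha/2$ and $\varepsilon=1/8$, and let $\ell$ be a large integer. For $r\ge1$ let $r^+$ be the least power of two with $r^+\ge r$. Take a finite metric space $X$, with nonzero distances at least $1$, which contains
\begin{itemize}
\item the dilated grids $2^{k-1}G$ for $2m\le2^k\le2^\ell$,
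\item a triangle with sides $r,r^+,r^+$ for each nonzero distance $r$ in these grids,
\item a pair at distance $2^k$ for each $0\le k\le\ell$.
\end{itemize}
Let $X'$ be given by the Ramsey theorem, with as many colours as there are dyadic intervals meeting $[C^{-1},C(\operatorname{diam}X)^\beta]$. Raise all nonzero distances below $1$ in $X'$ to $1$. This gives a metric and does not affect the original copies of $X$. We show that $X'$ has the required property.

Suppose that $f\colon X'\to\Wp(\R^2)$ satisfies both bounds. Colour each pair at distance at most $\operatorname{diam}X$ by $\lfloor\log_2\dwp(f(x),f(y))\rfloor$, and colour the other pairs arbitrarily. On some copy of $X$ we then have
$$
\Omega(d(x,y))\le\dwp(f(x),f(y))\le2\,\Omega(d(x,y))
$$
for a function $\Omega$. Choose $k\in\{0,\dots,\ell\}$ maximizing $2^{-\theta k}\Omega(2^k)$. The maximum is at least $2^{\theta\ell}/(2C)$ and at most $C2^{\beta k}$. So $2^k\ge2m$ if $\ell$ is large.

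Let $x\ne y$ be points of $G$, and put $r=2^{k-1}\|x-y\|_\infty$. The triangle inequality and the choice of $k$ give
$$
\Omega(r)\le4\,\Omega(r^+)\le4\,(r^+/2^k)^\theta\,\Om(2^k)\le4\,\|x-y\|_\infty^\theta\,\Omega(2^k).
$$
Restrict $f$ to the copy of $2^{k-1}G$ and shrink the plane by the factor $8\,\Omega(2^k)$. The resulting map on $G$ satisfies the hypothesis of Theorem \ref{thm:main}, and keeps points at distance $2$ at least $1/8$ apart. This is a contradiction.
\end{proof}

Every finite metric space embeds isometrically into $c_0$, and a coarse embedding of $c_0$ is Lipschitz at large distances. So (iii) shows that no coarse embedding of $c_0$ into $\Wp(\R^2)$ has a lower modulus growing like a positive power. Together with \cite[Theorem 1]{ANN}, part (i) determines the role of the dimension.

\begin{corollary}
Let $1<p<\infty$. The space $\Wp(\R^d)$ is $\theta$-snowflake universal for some $\theta\in(0,1]$ if and only if $d\ge3$.
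\end{corollary}

We close with a limitation of the method. Step 4 needs a modulus of continuity that beats a power of the logarithm. We therefore do not decide whether all finite metric spaces embed into $\Wp(\R^2)$ coarsely with a common, very slowly growing, lower modulus.

\end{document}
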